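\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{MainTheorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bd}{\bar d}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\title{Intrinsic volumes of smoothable Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Alesker conjectured that the intrinsic volumes of closed Riemannian $n$-manifolds converge along every noncollapsing Gromov--Hausdorff convergent sequence with a lower sectional curvature bound, and that the limits depend only on the limit space. We prove this for $V_{n-4}$, with no restriction on the singularities of the limit. This settles the conjecture in dimensions at most six.

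In every degree and dimension, we prove that the corresponding curvature measures converge outside a closed set of codimension at least two. Both results follow from a convergence principle for Mathai--Quillen forms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General background}

The theory of valuations on manifolds \cite{alesker_survey} carries integral geometry from convex bodies to curved spaces. Its operations are usually defined on smooth objects and then extended to singular ones by continuity. In this way Alesker and Bernig \cite{alesker_bernig} control the push-forward of generalized valuations and use it to define convolution. There the valuations degenerate while the manifold stays fixed. We study the basic valuations of Riemannian geometry when the manifold itself degenerates.

These valuations are the intrinsic volumes, which go back to Weyl \cite{weyl}. Let $(M,g)$ be a closed Riemannian $n$-manifold with curvature tensor $R$. In the notation of Section \ref{sec_forms}, its Lipschitz--Killing curvature measures and intrinsic volumes are
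\begin{equation} \label{eq_lk}
 \Lambda_k(M,\cdot)=\frac{[R^jg^k]}{(2\pi)^j\,j!\,k!}\,d\vol, \qquad V_k(M)=\Lambda_k(M,M), \qquad n-k=2j.
\end{equation}
Both are zero if $n-k$ is odd. Thus $V_n$ is the volume, $V_{n-2}$ is proportional to the total scalar curvature, and $V_0$ is the Euler characteristic.

Intrinsic volumes of convex bodies are continuous in the Hausdorff metric. In a joint project with Petrunin, Alesker proposed the following intrinsic counterpart \cite[Conjecture 3.2]{alesker_conj}.

\medskip
\noindent{\bf Conjecture.} {\it Let closed connected $n$-manifolds $M_i$ with a common lower bound on sectional curvature converge in the Gromov--Hausdorff sense to a compact $n$-dimensional Alexandrov space $X$. Then $V_k(M_i)$ converges for every $k$, and the limit depends only on $X$.}
\medskip

The case $k=n$ is due to Burago, Gromov and Perelman \cite{bgp}. The case $k=0$ follows from Perelman's stability theorem \cite{kapovitch}. Lebedeva and Petrunin \cite{lebedeva_petrunin} proved the case $k=n-2$, building on Petrunin's bound for the total scalar curvature \cite{petrunin_bound}. These results cover $n\leq 4$. In the remaining cases the integrand is nonlinear in $R$, so the weak convergence of curvature tensors proved in \cite{lebedeva_petrunin} does not apply. For recent uses of the Chern--Gauss--Bonnet formula in estimates of scalar curvature, see \cite{ge_li_li,hu}.

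\subsection{Results of the present paper}

A {\it smoothing} of a compact $n$-dimensional Alexandrov space $X$ consists of closed connected $n$-manifolds $M_i$ with sectional curvature at least $-1$ and Borel $\varepsilon_i$-isometries $a_i:M_i\to X$, where $\varepsilon_i\to0$. If a smoothing exists, $X$ is called {\it smoothable}.

\begin{MainTheorem} \label{thm_main}
Let $X$ be smoothable of dimension $n$, and let $k\geq n-4$. There is a finite signed measure $\Lambda_k(X,\cdot)$ on $X$ with the following property. For every smoothing, the measures $(a_i)_*\Lambda_k(M_i,\cdot)$ have bounded total variation and converge weakly to $\Lambda_k(X,\cdot)$.

In particular, the conjecture holds for $k=n-4$ in every dimension, and for all $k$ if $n\leq6$.
\end{MainTheorem}

Let $X^\delta$ be the open set of $(n,\delta)$-strained points of $X$. A smoothable space has no boundary, so $X\setminus X^\delta$ has Hausdorff dimension at most $n-2$ \cite{bgp}.

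\begin{MainTheorem} \label{thm_strained}
There is $\delta=\delta(n)>0$ with the following property. For every $k$ and every smoothing of $X$, the measures $(a_i)_*\Lambda_k(M_i,\cdot)$ have locally bounded total variation on $X^\delta$. They converge weakly there to a measure which depends only on $X$.

In particular, the conjecture holds for all $k$ if $X=X^\delta$.
\end{MainTheorem}

The set $X^\delta$ may contain a dense set of singular points. We do not prove the conjecture for $0<k<n-4$ when $X\neq X^\delta$, and we do not treat collapsing sequences. The restriction on $k$ in Theorem \ref{thm_main} enters only through the inequality $R^2\geq0$ for nonnegatively curved tensors. Its analogue for $R^3$ is false \cite{geroch}.

We prove more than the convergence of \eqref{eq_lk}. To a function $f$ we attach the Gaussian form
\begin{displaymath}
 \Theta(f)=\exp\left(-\tfrac12|df|^2+\Hess f+R\right)
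\end{displaymath}
of Mathai and Quillen \cite{mathai_quillen}, and we show by induction on the degree that its components converge. To compare two smoothings near a typical point, we replace $f$ by $f+\mu\cdot y$, where $y$ is a system of coordinates along the singular stratum through the point. The difference of the two limits then becomes a differential form in $\mu$ which is harmonic for a Witten Laplacian \cite{witten}. Such a form vanishes unless it has top degree, and in top degree it is determined by an Euler characteristic. The same argument, applied to a normalized sequence, gives the a priori bounds needed for Theorem \ref{thm_main}.

Gaussian integrals of this kind are familiar from \cite{adler_taylor}, and the choice of the typical point follows an idea of Preiss \cite{preiss}. For Theorem \ref{thm_strained} we also use charts with semiconcave coordinates, as in \cite{perelman_dc}, and the Monge--Amp\`ere equation, as in Serre's compensated integrability \cite{serre}.

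\subsection{Plan of the paper}

Section \ref{sec_forms} contains the algebra of double forms and two identities for $\Theta$. The convergence principle is stated in Section \ref{sec_principle} and proved in Section \ref{sec_proof}. Sections \ref{sec_four} and \ref{sec_strained} verify its hypothesis in the situations of Theorems \ref{thm_main} and \ref{thm_strained}.

\section{Double forms}
\label{sec_forms}

\subsection{Positivity}

Let $e^1,\ldots,e^n$ be an orthonormal coframe and $\bar e^1,\ldots,\bar e^n$ a second copy of it. We work in the exterior algebra on these $2n$ generators. An element has type $(p,q)$ if it has degree $p$ in the $e^i$ and degree $q$ in the $\bar e^i$. The coefficient of $e^1\bar e^1\cdots e^n\bar e^n$ in $\omega$ is denoted by $[\omega]$. We identify a symmetric bilinear form $H$ with $\sum H_{ij}e^i\bar e^j$ and put
\begin{displaymath}
 R=\tfrac14\sum R_{ijkl}\,e^i\bar e^ke^j\bar e^l,
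\end{displaymath}
where the $R_{ijij}$ are sectional curvatures. The unit sphere has $R=g^2/2$.

Let $\cC^p$ be the span of all products of $p$ symmetric forms. Then $\cC^2$ is the space of algebraic curvature tensors. The automorphism
\begin{equation} \label{eq_swap}
 e^i\mapsto\bar e^i,\qquad \bar e^i\mapsto -e^i
\end{equation}
fixes each element of $\cC^p$ and preserves $[\,\cdot\,]$.

For $\omega\in\cC^p$ and $\sigma=v_1\wedge\cdots\wedge v_p$, let $\omega(\sigma)$ be the value of $\omega$ on $(v_1,\bar v_1,\ldots,v_p,\bar v_p)$. We write $\omega\geq0$ if all these values are nonnegative. We set $\tr\omega=[\omega g^{n-p}]/(n-p)!$, and $\tr\omega=0$ if $p>n$. The trace is the sum of $\omega(\sigma)$ over the coordinate $p$-planes. It is also a positive multiple of the mean of $\omega(\sigma)$ over all unit simple $p$-vectors.

\begin{Lemma} \label{lemma_positive}
\begin{enumerate}
\item[(a)] If $\omega\geq0$ and $A\in\cC^1$ is nonnegative, then $\omega A\geq0$. If $\pm\eta\leq\omega$ and $\pm H\leq A$, then $\pm\eta H\leq\omega A$.
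\item[(b)] If $S\in\cC^2$ and $S\geq0$, then $S^2\geq0$.
\item[(c)] If $\eta,\omega\in\cC^p$ and $\pm\eta\leq\omega$, then for every covector $\alpha$
\begin{displaymath}
 |\eta|\leq C\tr\omega,\qquad |\alpha\eta|^2=|\bar\alpha\eta|^2\leq C\tr\omega\cdot\tr(\omega\alpha\bar\alpha),
\end{displaymath}
where $C$ depends only on $n$.
\end{enumerate}
\end{Lemma}

\proof
For the first part of (a), diagonalize $A$ on the given $(p+1)$-plane. The second part follows from
\begin{displaymath}
 2(\omega A\mp\eta H)=(\omega-\eta)(A\pm H)+(\omega+\eta)(A\mp H).
\end{displaymath}
Statement (b) is Milnor's observation that the Euler integrand of a four-dimensional curvature tensor with nonnegative sectional curvature is nonnegative \cite{chern}.

The space $\cC^p$ is spanned by the forms $\alpha_1\bar\alpha_1\cdots\alpha_p\bar\alpha_p$, and $\eta(\sigma)$ is the scalar product of $\eta$ with such a form. Hence the mean of $|\eta(\sigma)|$ is a norm on $\cC^p$. This gives the first inequality in (c).

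For the second one we may assume $\alpha=e^1$. Apply the first inequality after the substitution $e^1\mapsto te^1$, $\bar e^1\mapsto t\bar e^1$, with $0<t\leq1$. The components of $\eta$ which contribute to $\alpha\eta$ are multiplied by $1$ or by $t$. Therefore
\begin{displaymath}
 t|\alpha\eta|\leq C\big(\tr(\omega\alpha\bar\alpha)+t^2\tr\omega\big).
\end{displaymath}
Since $\tr(\omega\alpha\bar\alpha)\leq\tr\omega$, optimizing in $t$ finishes the proof.
\endproof

\subsection{The Gaussian form}

Let $f$ be a smooth function on a Riemannian $n$-manifold. Put $\bd f=\sum f_i\bar e^i$, and let $\Theta_p(f)\in\cC^p$ be the component of type $(p,p)$ of $\Theta(f)$. Consider the odd derivation
\begin{displaymath}
 \cD_f=\sum e^i\nabla_i-\sum f_i\frac{\partial}{\partial\bar e^i}.
\end{displaymath}
The Ricci identity and the second Bianchi identity give $\cD_f\Theta(f)=0$, as in \cite{mathai_quillen}. For any form $\omega$, the function $[\cD_f\omega]$ is a divergence. Hence
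\begin{equation} \label{eq_stokes}
 \int[\Theta(f)\,\cD_f\gamma]=0
\end{equation}
for every compactly supported $\gamma$. For a function $w$ we have
\begin{equation} \label{eq_rules}
 \cD_fw=dw,\quad \cD_f(dw)=0,\quad \cD_fg=df,\quad \cD_f(\bd w)=\Hess w-\langle df,dw\rangle.
\end{equation}
In particular,
\begin{equation} \label{eq_variation}
 \Theta(f)\,\cD_f(\bd w)=\left.\frac{d}{dt}\right|_{t=0}\Theta(f+tw).
\end{equation}

Fix a smooth function $\psi:\R\to[0,1]$ with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$.

\begin{Lemma} \label{lemma_gauss_bonnet}
Let $y:M\to\R^m$ and $u:M\to\R$ be smooth, let $B\subset\R^m$ be a closed ball, and suppose that $P=\{y\in B,\ u\leq2\}$ is compact. Assume that $y$ is a submersion on $P$, and that $(y,u)$ is a submersion on $P\cap\{u\geq1\}$. Put $\Pi=dy_1\bd y_1\cdots dy_m\bd y_m$. If $\rho_0$ is smooth and supported in $B$, then
\begin{multline*}
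 \int_{\R^m}\int_M\rho_0(y)\psi(u)[\Theta(f+\mu\cdot y)\Pi]\,d\mu=(2\pi)^{n/2}\chi(P)\int\rho_0\\
 +\int_{\R^m}\int_0^\infty\int_M\rho_0(y)\psi'(u)[\Theta(f+\mu\cdot y+\lambda u)\,du\,\bd u\,\Pi]\,d\lambda\,d\mu.
\end{multline*}
\end{Lemma}

\proof
Let first $m=0$ and put $I(\lambda)=\int\psi(u)[\Theta(f+\lambda u)]$. By \eqref{eq_stokes} and \eqref{eq_variation},
\begin{displaymath}
 I'(\lambda)=-\int\psi'(u)[\Theta(f+\lambda u)\,du\,\bd u].
\end{displaymath}
By the same identities, $I(\lambda)$ does not change if $u$ is perturbed inside $\{u<1\}$. We may thus assume that $u$ is a Morse function on $P$. As $\lambda\to\infty$, each critical point contributes $(2\pi)^{n/2}$ times the sign of its Hessian determinant. By the Poincar\'e--Hopf theorem, $I(\infty)=(2\pi)^{n/2}\chi(P)$.

In general, the factor $\Pi$ restricts all other forms to the fiber of $y$. Write $\mu=\mu_0+\mu'$, where $df+\mu_0\cdot dy$ is tangent to the fiber at the given point. Then $\Hess f+\mu_0\cdot\Hess y$ restricts to the intrinsic Hessian of $f$. Let $G$ be the Gram matrix of the $dy_a$. The Gaussian integral over $\mu'$ yields the factor $(2\pi)^{m/2}(\det G)^{-1/2}$ and replaces $R$ by
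\begin{displaymath}
 R+\tfrac12\sum (G^{-1})_{ab}\Hess y_a\Hess y_b.
\end{displaymath}
By the Gauss equation, this is the curvature of the fiber. The form $\Pi$ contributes $\det G$. The claim now follows from the coarea formula and the case $m=0$ on each fiber. Indeed, $P$ is a bundle over $B$, so every fiber has Euler characteristic $\chi(P)$.
\endproof

\section{A convergence principle}
\label{sec_principle}

\subsection{Admissible functions}

Fix two smoothings $M_i$, $M_i'$ of $X$. Fix also bounded weights $t_i,t_i'\geq0$ with $t_i-t_i'\to0$. We will use two cases: $t_i=t_i'=1$, and $t_i\to0$, $t_i'=0$.

Let $dm_i$ be the measure on $M_i\sqcup M_i'$ which equals $t_i\,d\vol$ on $M_i$ and $t_i'\,d\vol$ on $M_i'$. For a sequence of functions $\varphi_i$ on $M_i\sqcup M_i'$ we put
\begin{displaymath}
 \langle\varphi\rangle=\lim_i\left(t_i\int_{M_i}\varphi_i-t_i'\int_{M_i'}\varphi_i\right).
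\end{displaymath}
Limits of integrals are taken along a fixed nonprincipal ultrafilter. Functions on $X$ and subsets of $X$ are pulled back by the approximation maps. We often omit the index $i$, and constants never depend on it.

\begin{Definition}
A {\rm semiconcave function} is a sequence of smooth functions $f_i$ on $M_i\sqcup M_i'$ which converges uniformly to a function on $X$ and satisfies $\Hess f_i\leq Cg$. An {\rm admissible function} is a difference of two semiconcave ones. An admissible function $h$ is {\rm dominated} by a semiconcave function $f$ if $\pm\Hess h_i\leq C(Cg-\Hess f_i)$ for some $C$ and all large $i$.
\end{Definition}

We use the same letter for the limit on $X$. Admissible functions have bounded gradients, and smooth functions of admissible functions are admissible. The limit of a semiconcave function is semiconcave on $X$.

We will use the smoothing theorem of Greene and Wu \cite{greene_wu}. It approximates a Lipschitz semiconcave function on a manifold uniformly by smooth ones, with almost the same Lipschitz and semiconcavity constants. Thus, for every $q\in X$ and $\varepsilon>0$, some semiconcave function has limit $\dist_q$ outside $B(q,\varepsilon)$.

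A {\it test form} is a product of factors $g$, $dF$ and $\bd F$ with admissible functions $F$. For an open set $W\subset X$, we consider the following statement.

\medskip
\noindent $(\mathrm V_p)$\quad {\it $\langle\rho\,[\Theta_p(f)\gamma]\rangle=0$ for all $\rho\in C_c(W)$, all admissible $f$, and all test forms $\gamma$ of type $(n-p,n-p)$.}
\medskip

The statement $(\mathrm V_{-1})$ is vacuous.

\subsection{Majorants}

\begin{Definition} \label{def_majorant}
Let $f$ be semiconcave. A {\rm majorant of order $p$} for $f$ on $W$ consists of nonnegative quadratic forms $\cE_i$ on covectors and functions $e_i\geq\tr\cE_i$, defined and continuous on a neighborhood of the preimage of $W$, with the following properties.
\begin{enumerate}
\item[(M1)] Let $\eta=R^a\Hess h_1\cdots\Hess h_b$, where the $h_l$ are dominated by $f$. If $2a+b\leq p$, then $|\eta|\leq Ce$. If $2a+b=p$, then $|\alpha\eta|^2\leq Ce\,\cE(\alpha,\alpha)$ for all covectors $\alpha$. Here $C$ may depend on the $h_l$.
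\item[(M2)] The integrals $\int_We_i\,dm_i$ are bounded.
\item[(M3)] For all smooth functions $w$ and $\rho\geq0$ on $M_i$ or $M_i'$, with $\rho$ supported over $W$,
\begin{displaymath}
 \left|\int\rho\,\langle\cE,\Hess w\rangle\right|\leq C\sup_{\rho>0}|dw|\int(\rho+|d\rho|)\,e.
\end{displaymath}
\end{enumerate}
\end{Definition}

\begin{Proposition}[Convergence principle] \label{prop_principle}
Let $0\leq p\leq n$. Suppose that every semiconcave function has a majorant of order $p$ on $W$. Then $(\mathrm V_{p-1})$ implies $(\mathrm V_p)$.
\end{Proposition}

\begin{Corollary} \label{cor_principle}
Suppose that, for any two smoothings of $X$ with weights $1$, every semiconcave function has majorants of orders $0,\ldots,p$ on $W$. Then, for every smoothing, the measures
\begin{displaymath}
 (a_i)_*\big([\Theta_p(f_i)\gamma_i]\,d\vol\big)
\end{displaymath}
have bounded total variation on $W$ and converge weakly there. The limit depends only on $X$ and on the limits of $f$ and of the functions occurring in $\gamma$.
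\end{Corollary}

\proof
The bound follows from (M1) and (M2). By induction, $(\mathrm V_p)$ holds for any two smoothings. In particular it holds for two subsequences of one smoothing. Hence all subsequential limits coincide.
\endproof

Taking $f=0$ and $\gamma=g^{n-p}$ gives a constant multiple of $\Lambda_{n-p}$.

\section{Proof of the convergence principle}
\label{sec_proof}

We refer to \cite{bgp,petrunin_semiconcave} for tangent cones, differentials of semiconcave functions and the splitting theorem. Since there is no collapse, the volumes of $M_i$ and $M_i'$ are bounded below. We use two consequences, valid for small $r$ with constants independent of $i$.
\begin{itemize}
\item Every ball of radius $r$ has volume at least $cr^n$, by the Bishop--Gromov inequality.
\item Every ball of radius $r$ is contractible in the concentric ball of radius $C_0r$, by a theorem of Grove and Petersen \cite{grove_petersen,petersen}.
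\end{itemize}

\subsection{Choice of a point}

Fix $f$ and $\gamma$ as in $(\mathrm V_p)$. Choose a countable set $\cF=\{f^1,f^2,\ldots\}$ of semiconcave functions whose span contains $f$ and the functions occurring in $\gamma$. We also require that, for each $q$ in a countable dense subset of $X$ and each $j$, some element of $\cF$ has limit $\dist_q$ outside $B(q,1/j)$.

If $c_j>0$ decreases fast enough, then $\sum_{j\leq i}c_jf^j_i$ is semiconcave and dominates every element of $\spn\cF$. Let $(\cE,e)$ be a majorant for this function. Define measures on $W$ by
\begin{displaymath}
 \nu(\rho)=\lim_i\int\rho\,e_i\,dm_i,\qquad \sigma(\rho)=\langle\rho\,[\Theta_p(f)\gamma]\rangle.
\end{displaymath}
By (M1) and (M2), $\nu$ is finite and $\sigma=\kappa\nu$ with a bounded density $\kappa$. We must show that $\kappa=0$ almost everywhere.

For $F\in\cF$, $z\in X$ and $s>0$, put
\begin{multline*}
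 E_F(z,s)=\frac1s\max_{|zx|\leq s}\ \min_{x'\in X}\Big(\big||zx'|-2|zx|\big|+\big||xx'|-|zx|\big|\\
 +|F(x')-2F(x)+F(z)|\Big).
\end{multline*}
This function is continuous. It tends to $0$ as $s\to0$, because $T_zX$ is a cone and $d_zF$ is homogeneous. By Egorov's theorem, $\nu$-almost all of $W$ is covered by countably many compact sets $Z$ on each of which $E_F(\cdot,s)\to0$ uniformly, for every $F\in\cF$.

We recall two facts about finite measures on doubling metric spaces \cite[Section 3]{hytonen}. At $\nu$-almost every point $x$ and for every $\Lambda>1$, there are radii $r\to0$ along which $\nu(B(x,\Lambda r))/\nu(B(x,r))$ is bounded. Moreover, the Lebesgue differentiation theorem holds almost everywhere along all sequences of radii for which this ratio is bounded with $\Lambda=5$.

It therefore suffices to prove $\kappa(x_0)=0$ at a point $x_0\in Z$ which has such radii and is, in this sense, a Lebesgue point of $\kappa$ and of the indicator function of $Z$.

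Let $T=T_{x_0}X$. Define $L\subset T$ as the set of vectors $v$ which have an opposite vector $-v$ and satisfy $dF(-v)=-dF(v)$ for all $F\in\cF$. Here $dF=d_{x_0}F$ is concave and homogeneous. By the splitting theorem, $L$ is a Euclidean factor of $T$. Thus
\begin{displaymath}
 T=L\times T',\qquad dF(v,w)=\langle F',v\rangle+dF(0,w)
\end{displaymath}
for some $F'\in L$. We identify $L$ with $\R^m$ and extend $F\mapsto F'$ linearly to $\spn\cF$.

\begin{Lemma} \label{lemma_spine}
\begin{enumerate}
\item[(a)] If $r_j\to0$ and points $z_j\in Z$ converge in $(r_j^{-1}X,x_0)$ to $v\in T$, then $v\in L$.
\item[(b)] The vectors $F'$ with $F\in\cF$ span $L$.
\end{enumerate}
\end{Lemma}

\proof
For (a), use the uniform convergence of $E_F$ with $z=z_j$ and $x=x_0$. In the limit we obtain a vector $v'$ opposite to $v$ with $dF(v')=-dF(v)$. An opposite vector is unique, so $v'$ does not depend on $F$.

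For (b), suppose that a unit vector $v\in L$ is orthogonal to all $F'$. By the first variation formula, every shortest path from $x_0$ to a point of our dense set is orthogonal to $v$. Angles with $v$ and with $-v$ are lower semicontinuous. Hence every point of $X$ is reached by a shortest path orthogonal to $v$. An interior point of a shortest path is reached by only one, so all geodesic directions at $x_0$ are orthogonal to $v$. This contradicts their density.
\endproof

Choose $y_1,\ldots,y_m\in\spn\cF$ such that $y_1',\ldots,y_m'$ is the standard basis of $\R^m$. After subtracting constants we may assume $y(x_0)=0$. We write $B_t$ for the ball of radius $t$ about $x_0$, or about a lift of $x_0$ to $M_i$ or $M_i'$. Fix $0<\eta<1/100$ so small that, for all small $r$ and large $i$,
\begin{equation} \label{eq_eta}
 B_{3C_0\eta r}\subset B_{r/2}\cap\{|y|<r/20\}.
\end{equation}

From now on, $r$ runs through a sequence tending to $0$ along which $\nu(B_{25r})\leq C\nu(B_{\eta r})$. Put $\nu_r=\nu(B_{5r})$. Then
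\begin{equation} \label{eq_density}
 \nu(B_{5r}\setminus Z)=o(\nu_r),\qquad \int_{B_{5r}}|\kappa-\kappa(x_0)|\,d\nu=o(\nu_r).
\end{equation}
The symbol $o(\cdot)$ always refers to letting first $i\to\infty$ and then $r\to0$.

\subsection{Gradients near the point}

We use the following standard consequence of Toponogov's theorem.

\begin{Lemma} \label{lemma_slope}
Let pointed manifolds $(N_j,x_j)$ with a common lower curvature bound converge to $(T,x)$. Let $F_j$ be uniformly Lipschitz and semiconcave near $x_j$, differentiable at $x_j$, and convergent to $F$. Suppose that $c$ is a unit speed shortest path with $c(0)=x$ in its interior, and that $F\circ c$ is differentiable at $0$. Let $\xi_j$ be the direction of a shortest path from $x_j$ to a lift of $c(t_0)$, where $t_0>0$. Then $dF_j(\xi_j)\to(F\circ c)'(0)$.
\end{Lemma}

\proof
These shortest paths converge to $c|_{[0,t_0]}$, since geodesics in $T$ do not branch. Semiconcavity gives $\liminf dF_j(\xi_j)\geq(F\circ c)'(0)$. For the directions $\xi_j^-$ obtained from the reversed path, it gives $\liminf dF_j(\xi_j^-)\geq-(F\circ c)'(0)$. By Toponogov's theorem, $\xi_j+\xi_j^-\to0$.
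\endproof

We apply this lemma after rescaling by $1/r$. For $1\leq a\leq m$, let $z_a$ be the distance function from a point far out on the negative $a$-th axis of $L$, normalized by $z_a(x_0)=0$. If the rescaled distance of this point tends to infinity slowly enough, then $z_a/r$ converges to the $a$-th coordinate on $L\times T'$. For $q\in B_r$ in $M_i$ or $M_i'$, put
\begin{displaymath}
 h_q=\frac{\dist_q^2-|z-z(q)|^2}{2r}-\mathrm{const},\qquad h_q(x_0)=0.
\end{displaymath}
Every limit of the functions $h_q/r$ vanishes on $L$ and is constant on the lines parallel to $L$.

Apply Lemma \ref{lemma_slope} to the lines parallel to the $a$-th axis. For the function $z_a$ it shows that $\nabla z_a$ differs by $o(1)$ from the direction $\xi$ of the lemma. Applying it to the other functions, we obtain almost everywhere on $B_{5r}$, uniformly in $q$,
\begin{equation} \label{eq_gradients}
\begin{gathered}
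 \langle dz_a,dz_b\rangle=\delta_{ab}+o(1),\qquad \langle dz_a,dh_q\rangle=o(1),\\
 \langle dz_a,dF\rangle=F_a'+o(1)\quad\text{for each } F\in\spn\cF.
\end{gathered}
\end{equation}

Next choose a smooth function $\phi$ with $0\leq\phi'\leq1$ which is constant near $0$ and satisfies $\phi(t)=t$ for $t\geq\eta/2$. For fixed $r$, let $u$ be a semiconcave function with limit $r\phi(\dist_{x_0}/r)$, such that $|du|\leq2$ and $\Hess u\leq Cg/r$ on $B_{10r}$. Apply Lemma \ref{lemma_slope} to the rays from the vertex of $T$. At each point of $B_{5r}\setminus B_{\eta r}$ we find a unit vector $\xi$ with
\begin{equation} \label{eq_radial}
 du(\xi)=1+o(1),\qquad dy(\xi)=\frac{y}{\dist_{x_0}}+o(1).
\end{equation}

\subsection{Transversal directions}

Let $\pi$ be the orthogonal projection of covectors onto the complement of $dz_1,\ldots,dz_m$. Let $\tau$ be the trace of $\cE$ on the range of $\pi$.

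\begin{Lemma} \label{lemma_transversal}
We have $\displaystyle\lim_i\int_{B_{3r}}\tau\,dm_i=o(\nu_r)$.
\end{Lemma}

\proof
Take a cutoff function $\rho$ which equals $1$ on $B_{3r}$, is supported in $B_{4r}$, and satisfies $|d\rho|\leq C/r$. Write $J=\int_{B_{4r}}e$. Suppose that $|dw|\leq C$ and $\Hess w\leq Cg/r$ on $B_{4r}$. Then $\langle\cE,Cg/r-\Hess w\rangle\geq0$, so (M3) gives
\begin{displaymath}
 \int\rho\,|\langle\cE,\Hess w\rangle|\leq CJ/r.
\end{displaymath}

The function $h=h_q$ is a difference of two such functions. They are not smooth, but we may smooth them and pass to the limit, since the gradients then converge almost everywhere. Fix $\varepsilon>0$, put $\Psi(t)=\sqrt{t^2+\varepsilon^2r^2}$, and apply (M3) to $\Psi(h)$. Since $|\Psi'|\leq1$, we get
\begin{displaymath}
 \int\rho\,\Psi''(h)\,\cE(dh,dh)\leq CJ/r.
\end{displaymath}
On $[-\varepsilon r,\varepsilon r]$ we have $\Psi''\geq(3\varepsilon r)^{-1}$. Hence
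\begin{equation} \label{eq_tube}
 \int_{B_{3r}}\cE(dh_q,dh_q)\leq C\varepsilon J+C\int_{B_{3r}\cap\{|h_q|>\varepsilon r\}}e.
\end{equation}

By Lemma \ref{lemma_spine}(a), $h_q=o(r)$ over $Z\cap B_{5r}$, uniformly in $q$. The last domain of integration therefore lies over the closed set of points of $\bar B_{4r}$ at distance at least $c\varepsilon r$ from $Z$. This set does not depend on $q$, and by \eqref{eq_density} its $\nu$-measure is $o(\nu_r)$.

At almost every point $x$, \eqref{eq_gradients} gives $dh_q=-\pi(\log_xq)/r+o(1)$. Let $\alpha$ be a unit covector at $x\in B_{3r}$. By the Rauch comparison theorem, the set of $q\in B_r$ with $|\alpha(\log_xq)|\leq sr$ has volume at most $Csr^n$. Since $\vol B_r\geq cr^n$, the mean of $\alpha(\log_xq)^2$ over $q\in B_r$ is at least $cr^2$. Consequently
\begin{displaymath}
 \tau\leq\frac{C}{\vol B_r}\int_{B_r}\cE(dh_q,dh_q)\,dq+o(1)\,e.
\end{displaymath}
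Averaging \eqref{eq_tube} over $q$, we obtain $\lim_i\int_{B_{3r}}\tau\,dm_i\leq C\varepsilon\nu_r+o(\nu_r)$. The constant $C$ does not depend on $\varepsilon$, and the lemma follows.
\endproof

\subsection{The limit equations}

Choose a smooth function $\rho_0:\R^m\to[0,1]$ which is supported in the ball of radius $1/10$ and equals $1$ on the ball of radius $1/20$. Put
\begin{displaymath}
 \rho_r=\rho_0(y/r)\,\psi(u/r).
\end{displaymath}
For fixed $r$, this function is admissible. It is supported in $B_{3r}$ and equals $1$ on $B_{\eta r}$.

Let $d=n-p$. For a test form $\beta$ of type $(d,d)$ built from functions in $\spn\cF$, and for $\mu\in\R^m$, put
\begin{displaymath}
 U_r(\mu;\beta)=\nu_r^{-1}\big\langle\rho_r\,[\Theta_p(f+\mu\cdot y)\beta]\big\rangle.
\end{displaymath}
By \eqref{eq_gradients}, $|df+\mu\cdot dy|\geq|\mu|/2-C$ on $B_{3r}$. Together with (M1), this bounds every $\mu$-derivative of the integrand by $Ce^{-|\mu|^2/16}e$. Hence limits in $i$ commute with derivatives and integrals in $\mu$, and the functions $U_r(\cdot\,;\beta)$ are bounded in the Schwartz space.

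Pass to a subsequence of radii such that $U_r(\cdot\,;\beta)$ converges to a Schwartz function $U(\cdot\,;\beta)$ whenever $\beta$ is a polynomial of type $(d,d)$ in the $dy_a$ and $\bd y_a$ with constant coefficients. We regard these as $2m$ free generators and put $Q=\sum dy_a\bd y_a$.

For general $\beta$, let $\beta'$ be obtained by the substitutions
\begin{displaymath}
 dF\mapsto\sum F_a'\,dy_a,\qquad \bd F\mapsto\sum F_a'\,\bd y_a,\qquad g\mapsto Q.
\end{displaymath}
By \eqref{eq_gradients}, the difference $\beta-\beta'$ is, up to $o(1)$, a sum of bounded terms containing a factor $\alpha$ or $\bar\alpha$ with $\alpha$ in the range of $\pi$. By (M1), these terms contribute at most $Ce^{-|\mu|^2/16}(e\tau)^{1/2}$ to the integrand and to each of its $\mu$-derivatives. Lemma \ref{lemma_transversal} and the Cauchy--Schwarz inequality give
\begin{equation} \label{eq_replace}
 U_r(\cdot\,;\beta)\to U(\cdot\,;\beta')
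\end{equation}
in the Schwartz space.

\begin{Lemma} \label{lemma_witten}
If $d\neq m$, then $U=0$. If $d=m$, then $U=0$ provided that $\int U(\mu;\Pi)\,d\mu=0$, where $\Pi=dy_1\bd y_1\cdots dy_m\bd y_m$.
\end{Lemma}

\proof
For $d>m$ there is nothing to prove. Write $\partial_a=\partial/\partial\mu_a$, and let $\iota_a$ and $\bar\iota_a$ be the odd derivatives with respect to $dy_a$ and $\bd y_a$.

Let $\beta$ be a constant polynomial of type $(d,d+1)$. Apply \eqref{eq_stokes} with the function $f+\mu\cdot y$ to the form $\rho_r\beta$. The term containing $d\rho_r$ involves $\Theta_{p-1}$. For each fixed $r$ and $\mu$, its limit vanishes by $(\mathrm V_{p-1})$. Using \eqref{eq_variation} for the other terms, we obtain
\begin{equation} \label{eq_first}
 \sum_a\partial_aU(\mu;\bar\iota_a\beta)=0.
\end{equation}
By the symmetry \eqref{eq_swap}, for $\beta$ of type $(d+1,d)$ we also have
\begin{equation} \label{eq_closed}
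 \sum_a\partial_aU(\mu;\iota_a\beta)=0.
\end{equation}

Now let $\beta$ have type $(d-1,d)$, and apply \eqref{eq_stokes} to $\rho_rg\beta$. By \eqref{eq_rules}, \eqref{eq_replace} and $(\mathrm V_{p-1})$,
\begin{displaymath}
 \sum_a(\mu_a+f_a')\,U(\mu;dy_a\beta)+\sum_a\partial_aU(\mu;Q\,\bar\iota_a\beta)=0.
\end{displaymath}
Since $\bar\iota_aQ=-dy_a$, equation \eqref{eq_first} for $Q\beta$ shows that the second sum equals $\sum_a\partial_aU(\mu;dy_a\beta)$. Thus
\begin{equation} \label{eq_coclosed}
 \sum_a(\partial_a+\mu_a+f_a')\,U(\mu;dy_a\beta)=0.
\end{equation}

Fix a multi-index $K$ of length $d$, and consider the differential form
\begin{displaymath}
 \Omega=\sum_{|I|=d}U(\mu-f';dy_I\,\bd y_K)\,d\mu_I
\end{displaymath}
on $\R^m$. By \eqref{eq_closed}, it is closed. By \eqref{eq_coclosed}, it is annihilated by the operator $\sum_a(\partial_a+\mu_a)\,i_{\partial_a}$, where $i_{\partial_a}$ denotes contraction. The anticommutator of this operator with the exterior derivative acts on the coefficients of $d$-forms as $\Delta+\mu\cdot\nabla+d$.

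The Fourier transform $\hat\Omega$ of the coefficients therefore satisfies
\begin{displaymath}
 \zeta\cdot\nabla\hat\Omega=(d-m-|\zeta|^2)\,\hat\Omega.
\end{displaymath}
In other words, $e^{|\zeta|^2/2}\hat\Omega(\zeta)$ is homogeneous of degree $d-m$. It is continuous at $0$. Hence it vanishes if $d<m$, and it is the constant $\hat\Omega(0)$ if $d=m$.
\endproof

\subsection{The top degree}

\begin{Lemma} \label{lemma_top}
If $d=m$, then $\int U(\mu;\Pi)\,d\mu=0$.
\end{Lemma}

\proof
Fix a small $r$ and let $i$ be large. In either manifold consider
\begin{displaymath}
 P=\{|y|\leq r/10,\ u\leq2r\}.
\end{displaymath}
By \eqref{eq_gradients}, $y$ is a submersion on $P$. On $P\cap\{u\geq r\}$, evaluate $(dy,du)$ on the vectors $\nabla z_1,\ldots,\nabla z_m$ and $\xi$. By \eqref{eq_gradients} and \eqref{eq_radial}, the resulting matrix is, up to $o(1)$,
\begin{displaymath}
 \begin{pmatrix} \mathrm{Id} & y/\dist_{x_0}\\ b & 1\end{pmatrix},\qquad |b|\leq2,\quad |y|/\dist_{x_0}\leq1/5.
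\end{displaymath}
So $(y,u)$ is a submersion there, and
\begin{equation} \label{eq_coercive}
 |df+\mu\cdot dy+\lambda\,du|\geq c(|\mu|+|\lambda|)-C.
\end{equation}

We claim that $P$ is contractible. By \eqref{eq_radial} and a partition of unity, there is a smooth vector field on $B_{4r}\setminus B_{\eta r}$ along which $u$ increases at rate at least $1/2$, and along which $|y|$ strictly increases where $|y|=r/10$. Cut this field off near $B_{\eta r}$. Its backward flow deforms $P$, within $P$, into $B_{3\eta r}$. That ball is contractible in $B_{3C_0\eta r}$, which lies in $P$ by \eqref{eq_eta}. This proves the claim, so $\chi(P)=1$ in both manifolds.

Apply Lemma \ref{lemma_gauss_bonnet} to $y/r$ and $u/r$. The first term on its right hand side is the same for $M_i$ and $M_i'$. It does not contribute to the limit, because $t_i-t_i'\to0$.

The second term involves only $\Theta_{p-1}$, since $du\,\bd u\,\Pi$ has type $(d+1,d+1)$. For fixed $\mu$ and $\lambda$, its limit vanishes by $(\mathrm V_{p-1})$. By \eqref{eq_coercive} and a majorant for a function dominating $f$, $y$ and $u$, its inner integrals are equicontinuous in $(\mu,\lambda)$ and have uniform Gaussian decay. We may thus take the limit under the integral sign. It follows that $\int U_r(\mu;\Pi)\,d\mu=0$ for all small $r$.
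\endproof

\proof[Proof of Proposition \ref{prop_principle}]
By Lemmas \ref{lemma_witten} and \ref{lemma_top}, $U=0$. Hence \eqref{eq_replace} gives
\begin{displaymath}
 \sigma(\rho_r)=\nu_r\,U_r(0;\gamma)=o(\nu_r).
\end{displaymath}
On the other hand, $\sigma(\rho_r)=\kappa(x_0)\nu(\rho_r)+o(\nu_r)$ by \eqref{eq_density}, and $\nu(\rho_r)\geq\nu(B_{\eta r})\geq c\nu_r$. Thus $\kappa(x_0)=0$.
\endproof

\section{Majorants of order at most four}
\label{sec_four}

Let $M$ be a closed $n$-manifold with sectional curvature at least $-1$. Let $\varepsilon_0\leq1$ be a small constant depending only on $n$. Consider smooth functions $v$ with
\begin{equation} \label{eq_class}
 \Hess v\geq-g,\qquad |dv|\leq\varepsilon_0.
\end{equation}
Put $\hat R=R+g^2/2\geq0$ and $A=\Hess v+2g\geq g$. Define
\begin{displaymath}
 \omega=\Theta(v)\exp(2g+g^2/2)=\exp\left(-\tfrac12|dv|^2+\hat R+A\right),
\end{displaymath}
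and let $\omega_p$ be its component in $\cC^p$.

For $p\leq5$, the form $\omega_p$ is a positive combination of the forms $\hat R^aA^{p-2a}$ with $a\leq2$. These are nonnegative by Lemma \ref{lemma_positive}. If $\pm H_l\leq CA$ and $2a+b\leq p\leq5$, the same lemma gives
\begin{equation} \label{eq_dominate}
 \pm R^aH_1\cdots H_b\,g^{p-2a-b}\leq C'\omega_p.
\end{equation}
In particular, $\tr\omega_l\leq C\tr\omega_p$ for $l\leq p\leq\min(n,5)$.

\begin{Lemma} \label{lemma_order}
Let $0\leq p\leq\min(n-1,4)$. For smooth functions $w$ and $\rho\geq0$,
\begin{equation} \label{eq_div}
 \left|\int\rho\tr(\omega_p\Hess w)\right|\leq C\sup_{\rho>0}|dw|\int\Big((\rho+|d\rho|)\tr\omega_p+\varepsilon_0\,\rho\tr\omega_{p+1}\Big).
\end{equation}
If $\varepsilon_0$ is small enough, then
\begin{equation} \label{eq_step}
 \int\tr\omega_{p+1}\leq C\int\tr\omega_p+C\int\tr\hat R^{(p+1)/2},
\end{equation}
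where the last term is absent for even $p$. The constants depend only on $n$.
\end{Lemma}

\proof
Put $k=n-p-1$. Apply \eqref{eq_stokes} with the function $v$ to the form $\rho\,\bd w\,g^k\exp(2g+g^2/2)$. By \eqref{eq_rules}, the integral of $\rho[\omega_p\Hess w\,g^k]$ equals the integral of
\begin{multline*}
 -[d\rho\,\bd w\,g^k\omega_p]+\rho\,\langle dv,dw\rangle[g^k\omega_{p+1}]\\
 +\rho\,\big[\bd w\,dv\,\big(kg^{k-1}\omega_{p+1}+2g^k\omega_p+g^{k+1}\omega_{p-1}\big)\big].
\end{multline*}
This implies \eqref{eq_div} by Lemma \ref{lemma_positive}(c).

Every summand of $\omega_{p+1}$ contains a factor $A$, except for the pure power of $\hat R$ when $p$ is odd. Hence
\begin{displaymath}
 \tr\omega_{p+1}\leq C\tr(\omega_pA)+C\tr\hat R^{(p+1)/2}.
\end{displaymath}
Now use \eqref{eq_div} with $w=v$ and $\rho=1$, and absorb the term containing $\omega_{p+1}$ on the right.
\endproof

Let $m_p(M)$ be the supremum of $\int\tr\omega_p$ over all $v$ satisfying \eqref{eq_class}. It is zero for $p>n$.

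\begin{Lemma} \label{lemma_majorant}
Let $p\leq\min(n,4)$. Suppose that $t_i(m_p+m_{p+1})(M_i)$ and $t_i'(m_p+m_{p+1})(M_i')$ are bounded. Then every semiconcave function has a majorant of order $p$ on $X$.
\end{Lemma}

\proof
If $f$ is semiconcave, then $v=-cf$ satisfies \eqref{eq_class} for small $c>0$. Put
\begin{displaymath}
 \cE(\alpha,\alpha)=\tr(\omega_p\alpha\bar\alpha),\qquad e=n(\tr\omega_p+\tr\omega_{p+1}).
\end{displaymath}
Property (M1) follows from \eqref{eq_dominate} and Lemma \ref{lemma_positive}(c). Property (M2) is the assumption. Property (M3) follows from \eqref{eq_div} if $p<n$, and it is trivial if $p=n$.
\endproof

\begin{Proposition} \label{prop_bounded}
For every smoothing and every $p\leq5$, the sequence $m_p(M_i)$ is bounded.
\end{Proposition}

\proof
The volumes are bounded, so $m_0$ and $m_1$ are bounded by \eqref{eq_step}. Let $j\in\{1,2\}$ with $2j\leq n$, and assume that $m_0,\ldots,m_{2j-1}$ are bounded. By \eqref{eq_step},
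\begin{displaymath}
 m_{2j}(M_i)+m_{2j+1}(M_i)\leq C(1+s_i),\qquad s_i=\int_{M_i}\tr\hat R^j.
\end{displaymath}
It remains to bound $s_i$.

Suppose that $s_i\to\infty$ along a subsequence. Take $M_i'=M_i$ and the weights $t_i=1/s_i$, $t_i'=0$. By Lemma \ref{lemma_majorant}, majorants of order $2j$ exist. The statement $(\mathrm V_{2j-1})$ holds, because $m_{2j-1}$ is bounded and $t_i\to0$. Proposition \ref{prop_principle} therefore gives $(\mathrm V_{2j})$. With $f=0$, $\rho=1$ and $\gamma=g^{n-2j}$, this says
\begin{displaymath}
 \lim_i t_i\int_{M_i}\tr R^j=0.
\end{displaymath}
But $\hat R^j-R^j$ involves only lower powers of $R$, so the integral of its trace is bounded. The limit above is thus equal to $1$, a contradiction.
\endproof

\proof[Proof of Theorem \ref{thm_main}]
By Proposition \ref{prop_bounded} and Lemma \ref{lemma_majorant}, the hypothesis of Corollary \ref{cor_principle} holds with $W=X$ for every $p\leq\min(n,4)$. The corollary, with $f=0$ and $\gamma=g^k$, gives the convergence of the measures. Testing against the constant function $1$ gives the convergence of $V_k$.

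If $n\leq6$, the only nonzero intrinsic volume with $k<n-4$ is $V_0$ for $n=6$. By Perelman's stability theorem \cite{kapovitch}, $M_i$ is homeomorphic to $X$ for large $i$. Hence $V_0(M_i)=\chi(X)$ for large $i$.
\endproof

\section{Majorants near strained points}
\label{sec_strained}

We construct majorants of all orders by comparing $R$ with the square of the Hessian of a convex function in a chart. We may assume $n\geq2$. In this section, $B_t$ denotes the Euclidean ball of radius $t$ about the origin, $g_0$ is the Euclidean metric, and $D^2$ is the Euclidean Hessian. Traces and exterior derivatives are also Euclidean.

Let $S\geq0$ be closed with values in $\cC^l$, and let $v$ be smooth and convex. For $l+b\leq n$, integration by parts and Lemma \ref{lemma_positive} give
\begin{displaymath}
 \int\rho\tr\big(S(D^2v)^b\big)\leq C\sup|dv|\int|d\rho|\tr\big(S(D^2v)^{b-1}\big).
\end{displaymath}
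Iterating, we obtain for $s<t$ the inequality of Chern--Levine--Nirenberg type
\begin{equation} \label{eq_cln}
 \int_{B_s}\tr\big(S(D^2v)^b\big)\leq C_{s,t}\,\sup_{B_t}|dv|^b\int_{B_t}\tr S.
\end{equation}

\subsection{Domination of closed positive forms}

\begin{Proposition} \label{prop_domination}
Let $S$ be a smooth closed $\cC^2$-valued form on $B_3$ with $S\geq g_0^2$ and $\int_{B_2}\tr S\leq K$. Then there is a smooth convex function $v$ near $\bar B_1$ such that
\begin{displaymath}
 |dv|\leq C,\qquad S\leq C(D^2v)^2\quad\text{on } B_1,
\end{displaymath}
where $C$ depends only on $n$ and $K$.
\end{Proposition}

\proof
For a positive definite symmetric form $A$, let $s_x(A)$ be the trace of $S_x$ with respect to the scalar product $A$. Then $s_x(A)\det A=\tr(S_xA^{n-2})/(n-2)!$. If $A$ is diagonal in a basis $v_1,\ldots,v_n$, then
\begin{displaymath}
 s_x(A)=\sum_{a<b}\frac{S_x(v_a\wedge v_b)}{A(v_a,v_a)\,A(v_b,v_b)}.
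\end{displaymath}
Any two positive definite forms are diagonal in a common basis, so $s_x$ is a convex function of $A$. It suffices to find $v$ with bounded gradient and with $s_x(D^2v)$ bounded on $\bar B_1$.

Let $\theta$ be a probability measure on $\bar B_1$, and let $\theta_\varepsilon$ be its convolution with an even mollifier of small radius $\varepsilon$. By \cite{cns}, the problem
\begin{displaymath}
 \det D^2w=1+\theta_\varepsilon\ \text{ in } B_3,\qquad w=0\ \text{ on }\partial B_3
\end{displaymath}
has a smooth convex solution. Alexandrov's maximum principle \cite{gutierrez} bounds $|w|$ in terms of $n$. By convexity, $|dw|\leq C_1$ on $B_2$. Now \eqref{eq_cln} gives
\begin{displaymath}
 \int s_x(D^2w)\,\theta_\varepsilon\,dx\leq C\int_{B_{3/2}}\tr\big(S(D^2w)^{n-2}\big)\leq C_2.
\end{displaymath}

If $\varepsilon$ is small, then $S_x\leq2S_{x'}$ whenever $x\in\bar B_1$ and $|x-x'|\leq\varepsilon$. Let $v$ be the convolution of $w$ with the same mollifier. Jensen's inequality yields
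\begin{equation} \label{eq_dual}
 \int s_x(D^2v)\,d\theta\leq2C_2.
\end{equation}

Consider all $\varphi\in C(\bar B_1)$ such that $\varphi(x)>s_x(D^2v)$ on $\bar B_1$ for some smooth $v$ with $D^2v>0$ and $|dv|\leq C_1$. They form an open convex set, which is stable under adding nonnegative functions. If this set did not contain the constant $2C_2+1$, the Hahn--Banach theorem would give a probability measure $\theta$ with $\int s_x(D^2v)\,d\theta\geq2C_2+1$ for all such $v$. This contradicts \eqref{eq_dual}.
\endproof

\subsection{Charts}

\begin{Lemma} \label{lemma_chart}
Let $\delta$ be small in terms of $n$, and let $x_0\in X^\delta$. There is a neighborhood $W$ of $x_0$ with the following property. For every smoothing and all large $i$, there is a chart $(x^1,\ldots,x^n)$ of $M_i$ onto $B_4$ which maps $a_i^{-1}(W)$ into $B_{1/4}$, and there is a further function $x^0$, such that:
\begin{enumerate}
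\item[(a)] $\Hess x^k\leq Cg$ and $|dx^k|\leq C$ for $0\leq k\leq n$;
\item[(b)] $C^{-1}g_0\leq g\leq Cg_0$, and all entries $g_{kl}$ are positive;
\item[(c)] $\partial x^0/\partial x^k\leq-1$ for $1\leq k\leq n$.
\end{enumerate}
\end{Lemma}

\proof
Lift an $(n,\delta)$-strainer at $x_0$ to $M_i$. Let $\alpha_k,\beta_k$ be Greene--Wu smoothings of the distance functions from its $k$-th pair of points. On a small ball of fixed radius, the $d\alpha_k$ are almost orthonormal and $d\alpha_k+d\beta_k$ is almost zero. The errors tend to $0$ with $\delta$ and the radius \cite{bgp}; this persists under smoothing by the argument of Lemma \ref{lemma_slope}. Put
\begin{displaymath}
 x^k=\alpha_k+\frac1{2n}\sum_l\beta_l,\qquad x^0=\sum_l\beta_l.
\end{displaymath}

Let $J$ be the matrix with all entries $1$. The Gram matrix of $dx^1,\ldots,dx^n$ is close to $\mathrm{Id}-\frac3{4n}J$. Hence its inverse $(g_{kl})$ is close to $\mathrm{Id}+\frac3nJ$. Moreover, $dx^0$ is close to $-2\sum_kdx^k$.

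Both $\alpha_k$ and $\beta_k$ are semiconcave, and their derivatives are almost opposite. These derivatives are therefore almost constant along short geodesics. It follows that $(x^1,\ldots,x^n)$ is a uniformly bi-Lipschitz diffeomorphism on a smaller ball of fixed radius. Its image contains a Euclidean ball of fixed radius about the image of the center. Translate the coordinates and multiply all $n+1$ functions by a constant.
\endproof

\subsection{Proof of Theorem \ref{thm_strained}}

We work in the chart of Lemma \ref{lemma_chart}. The Christoffel symbols form the symmetric forms $\Gamma^k=-\Hess x^k$, and for every function $h$
\begin{equation} \label{eq_hessian}
 D^2h=\Hess h+\sum_k\frac{\partial h}{\partial x^k}\,\Gamma^k.
\end{equation}
By (a), $\hat\Gamma^k=\Gamma^k+Cg\geq0$. By (a), (c) and \eqref{eq_hessian}, the function $w=C'|x|^2-x^0$ satisfies, for large $C'$,
\begin{displaymath}
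 D^2w\geq g_0+\sum_k\hat\Gamma^k.
\end{displaymath}
In particular, $\pm\Gamma^k\leq CD^2w$.

The coordinate formula for the curvature tensor states that the form
\begin{displaymath}
 S_0=R+\tfrac12\sum g_{kl}\Gamma^k\Gamma^l
\end{displaymath}
has the components
\begin{displaymath}
 (S_0)_{ijkl}=\tfrac12\big(\partial_j\partial_kg_{il}+\partial_i\partial_lg_{jk}-\partial_i\partial_kg_{jl}-\partial_j\partial_lg_{ik}\big).
\end{displaymath}
So $S_0$ is closed. Since $g_{kl}>0$, we have $\sum g_{kl}\hat\Gamma^k\hat\Gamma^l\geq0$. Together with $R\geq-g^2/2$, this gives $S_0\geq-Cg_0D^2w$. Hence
\begin{displaymath}
 S=S_0+C''g_0D^2w
\end{displaymath}
is closed and satisfies $S\geq g_0^2$ for large $C''$. Its components are combinations of second derivatives of the bounded functions $g_{kl}$ and $w$, with constant coefficients. Testing against a cutoff function bounds $\int_{B_2}\tr S$ independently of $i$. Let $v$ be the function given by Proposition \ref{prop_domination}.

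Now let $f$ be semiconcave. By \eqref{eq_hessian}, $D^2f\leq CD^2w$. For large $N$, put
\begin{displaymath}
 A=D^2(v+Nw-f)\quad\text{on } B_1.
\end{displaymath}
Then $A\geq D^2v+D^2w\geq g_0$, and $A$ is the Hessian of a convex function with bounded gradient. We have $0\leq S\leq CA^2$ and $\pm\Gamma^k\leq CA$. Also $\pm\Hess h\leq CA$ for every $h$ dominated by $f$.

Use Lemma \ref{lemma_positive}(c) with the scalar product $A$. It shows that $S$, the $\Gamma^k$, $R$ and $\Hess h$ have bounded components in an $A$-orthonormal frame. The same holds for their products. Consequently, for every $p$ and all $h_l$ dominated by $f$,
\begin{equation} \label{eq_all_orders}
 \pm R^a\Hess h_1\cdots\Hess h_b\leq CA^p,\qquad 2a+b=p.
\end{equation}

For $0\leq p\leq n$, put
\begin{displaymath}
 \cE(\alpha,\alpha)=\frac{\tr(A^p\alpha\bar\alpha)}{\sqrt{\det g}},\qquad e=C\big(\tr A^p+\tr A^{p+1}\big).
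\end{displaymath}
Property (M1) follows from \eqref{eq_all_orders}, from $A\geq g_0$ and from Lemma \ref{lemma_positive}(c). Property (M2) follows from \eqref{eq_cln} with $S=1$. For a smooth function $\varphi$, equation \eqref{eq_hessian} gives
\begin{displaymath}
 \int\rho\,\langle\cE,\Hess\varphi\rangle\,d\vol=\int\rho\tr(A^pD^2\varphi)\,dx-\sum_k\int\rho\,\frac{\partial\varphi}{\partial x^k}\tr(A^p\Gamma^k)\,dx.
\end{displaymath}
The first integral can be integrated by parts, since $A^p$ is closed. In the second one, $|\tr(A^p\Gamma^k)|\leq C\tr A^{p+1}$. This proves (M3).

Thus every point of $X^\delta$ has a neighborhood on which majorants of all orders exist. Corollary \ref{cor_principle} and a partition of unity on $X^\delta$ complete the proof. \qed

\end{document}
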